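\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sh}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Mp}{Mp}

\title[$L^p$ norms beyond the fourth moment]{$L^p$ Norms of Hecke eigenfunctions on the sphere beyond the fourth moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $L^2$-normalized spherical harmonic of degree $s$ which is an eigenfunction of the Hecke operators on the $2$-sphere has $L^p$ norm $O_\eps(s^\eps)$ for every $p\le 144/35$. This is the conjectured bound, in a range that extends past $p=4$. The proof combines an estimate for theta series with a sharp inequality valid for all spherical harmonics.
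\end{abstract}

\maketitle

\section{Introduction}

Consider a compact Riemannian surface and an $L^2$-normalized eigenfunction $u$ of its Laplacian, of frequency $\lambda$. By a theorem of Sogge \cite{Sog},
\begin{equation}\label{e:sogge}
\|u\|_p\lesssim
\begin{cases}
\lambda^{\frac14-\frac1{2p}} & \text{if } 2\le p\le 6,\\
\lambda^{\frac12-\frac2p} & \text{if } 6\le p\le\infty,
\end{cases}
\end{equation}
and the round sphere has eigenfunctions attaining both bounds. Non-positive curvature saves a factor $\sqrt{\log\lambda}$ for $p>6$ \cite{Ber,HT}. Brooks and Le Masson \cite{BLM} obtained the same saving on the sphere, for spherical harmonics that are also eigenfunctions of an average over algebraic rotations generating a free group.

Far more is expected in the presence of Hecke operators. Iwaniec and Sarnak \cite{IS} conjectured that Hecke eigenfunctions on a compact arithmetic hyperbolic surface satisfy
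\begin{equation}\label{e:conj}
\|u\|_p\lesssim_\eps\lambda^\eps
\end{equation}
for all $p$, and proved $\|u\|_\infty\lesssim_\eps\lambda^{5/12+\eps}$. VanderKam \cite{Van} proved the same sup norm bound on the sphere, where B\"ocherer, Sarnak and Schulze-Pillot \cite{BSS} conjecture that all moments are asymptotically Gaussian. For compact arithmetic hyperbolic surfaces, Humphries and Khan \cite{HK} showed $\|u\|_4\lesssim_\eps\lambda^{3/152+\eps}$, improving on Marshall \cite{Mar}, and Hou and Huang \cite{HH} showed $\|u\|_6\lesssim_\eps\lambda^{5/36+\eps}$. On the modular surface, Ki \cite{Ki} used the Fourier expansion at the cusp to prove \eqref{e:conj} for $p\le4$. See also \cite{Fis,SG} for related optimal bounds.

The exponent $4$ is a natural threshold. The fourth moment can be expressed through central values of $L$-functions by Parseval's identity and the Watson--Ichino formula, and this route stops at $p=4$. Moreover, since $\|u\|_\infty\lesssim\lambda^{2/p}\|u\|_p$, the bound \eqref{e:conj} for any $p>4$ already contains a power saving in the sup norm. In this article we prove \eqref{e:conj} on the sphere in a range that crosses this threshold. To our knowledge, the conjecture was not known for any $p>4$ on any arithmetic surface.

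\subsection{Hecke eigenfunctions on the sphere}
We identify $\Sh^2$ with the pure quaternions of norm one and give it the uniform probability measure. Let $\cH_s$ be the space of spherical harmonics of degree $s$, and let
$$N=2s+1$$
be its dimension. Let $\cO$ be the ring of Hurwitz quaternions. For odd $n$, the Hecke operator $T_n$ is
$$T_nf(x)=\frac1{2\sqrt n}\sum_{\gamma\in1+2\cO,\ |\gamma|^2=n}f(\gamma^{-1}x\gamma).$$
For a prime $q\equiv1\pmod4$, $T_q$ is the averaging operator of \cite{BLM} for the rotations of Lubotzky, Phillips and Sarnak \cite{LPS}. The $T_n$ are self-adjoint, commute, and preserve $\cH_s$. We call their joint eigenfunctions in $\cH_s$ \emph{Hecke eigenfunctions}; $L^2(\Sh^2)$ has an orthonormal basis of them.

\begin{thm}\label{t:main}
Let $\psi\in\cH_s$, $s\ge1$, be a Hecke eigenfunction with $\|\psi\|_2=1$. Then for every $\eps>0$,
$$\|\psi\|_p\lesssim_\eps s^\eps\qquad\text{for all }\ 2\le p\le\frac{144}{35}=4+\frac4{35}.$$
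\end{thm}

\begin{remark}
Interpolation with VanderKam's bound gives $\|\psi\|_p\lesssim_\eps s^{\frac5{12}-\frac{12}{7p}+\eps}$ for $p\ge144/35$. Thus \eqref{e:sogge} is improved by a power of $s$ for every $p>2$; at $p=6$ the exponent $1/6$ becomes $11/84$. We use all the Hecke operators, so the theorem does not cover the general rotations of \cite{BLM}.
\end{remark}

\subsection{Spherical harmonics of small energy}
The analytic half of the proof involves no arithmetic. Rotations act by conjugation on $\End(\cH_s)$, which decomposes as $\bigoplus_{l=0}^{2s}\cE_l$ with $\cE_l\simeq\cH_l$. We write $X_l$ for the component of $X$ in $\cE_l$, and $\|X\|$ for the Hilbert--Schmidt norm. The \emph{energy} of $X$ up to frequency $L$ is
$$M_X(L)=N\sum_{l\le L}\|X_l\|^2 .$$
For $X=\langle\,\cdot\,,\psi\rangle\psi$ we denote it by $M_\psi(L)$. The mass of $\psi$ defines a measure on the space of oriented great circles, and for $L\le\sqrt N$ the energy is essentially the squared $L^2$ norm of this measure smoothed at scale $1/L$. It has order $L^2$ for a Gaussian beam, $L$ for a zonal harmonic, and $1$ for a random harmonic.

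Throughout, $a\lessapprox b$ means that $a\lesssim_\eps s^\eps b$ for every $\eps>0$. We may and do assume that $s$ is large.

\begin{thm}\label{t:energy}
Let $0\le\eta\le\frac12$. Suppose that $\psi\in\cH_s$ satisfies $\|\psi\|_2\le1$ and
\begin{equation}\label{e:hyp}
M_\psi(L)\lessapprox L^{1-\eta}\qquad\text{for }1\le L\le\sqrt N .
\end{equation}
Then $\|\psi\|_p\lessapprox1$ for $p=\dfrac{16}{4-\eta}$.
\end{thm}

\begin{remark}
The exponent is sharp. The normalized zonal harmonic multiplied by $s^{-\eta/8}$ satisfies \eqref{e:hyp}, and its $L^p$ norm is $\gtrsim s^{\frac12-\frac2p-\frac\eta8}$.
\end{remark}

We will show that Hecke eigenfunctions satisfy \eqref{e:hyp} with $\eta=1/9$. Following an idea of Nelson \cite{Nel2}, we use theta series to express the energy through sums of Hecke eigenvalues along quadratic polynomials. We need no cancellation from the eigenvalues: the saving comes from a large sieve inequality for the weights in these sums. The resulting estimate involves central values of $\mathrm{GL}_2$ $L$-functions, and their convexity bound gives $\eta=0$, hence the $L^4$ bound. We then use this $L^4$ bound to dispose of the few central values that are large. Neither amplification nor subconvexity is used.

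The plan is as follows. Section \ref{s:plane} treats a model problem in the Euclidean plane, where the idea behind Theorem \ref{t:energy} is easiest to see. In Section \ref{s:energy} we carry it over to the sphere and prove Theorem \ref{t:energy}. Section \ref{s:hecke} contains the arithmetic and the proof of Theorem \ref{t:main}.

\section{The case of the plane}\label{s:plane}

We show that large values of a monochromatic wave are controlled by large values of a local average of its square. The argument is a one-step version of the high--low method of Guth, Maldague and Wang \cite{GMW}, and the statement is close to the amplitude dependent estimates of \cite{MG}. For $K\ge1$ put
$$\omega_K(y)=K^{-2}(1+|y|^2/K^2)^{-6},\qquad \cA_Ku=|u|^2*\omega_K .$$

\begin{prop}\label{p:plane}
For every $\eps>0$ there is $c>0$ with the following property. Let $c^{-1}\le K\le R$ and $A>0$. Let $u\in L^2(\R^2)$ have Fourier support in $\{||\xi|-1|\le1/R\}$, and assume that
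\begin{equation}\label{e:alt}
K^2\le R\qquad\text{or}\qquad K^{1+\eps}\|u\|_2^2\le cR^2A^2 .
\end{equation}
Then
$$A^4\,\bigl|\{|u|>A\}\bigr|\lesssim_\eps K^{3\eps}\int_{\{\cA_Ku\,\ge\, cK^{-1-\eps}A^2\}}(\cA_Ku)^2 .$$
\end{prop}

Fix an integer $Q\ge10$ with $Q^\eps\ge36$. Constants in this section may depend on $Q$. Decreasing $K$ by a bounded factor, we may assume that $K=Q^J$. For $0\le j\le J$, cut the unit circle into $10Q^j$ equal arcs, said to be of level $j$, so that each arc of level $j<J$ has $Q$ children.

To each arc $\sigma$ of level $J$ attach a smooth function $\zeta_\sigma\ge0$ with $|\partial^\alpha\zeta_\sigma|\lesssim_\alpha K^{|\alpha|}$, supported in the part of $\{||\xi|-1|\le2/K\}$ lying over the double of $\sigma$. We arrange that $\sum_\sigma\zeta_\sigma=1$ on the support of $\hat u$. Set $\hat u_\sigma=\zeta_\sigma\hat u$ and, for an arc $\tau$ of any level,
$$u_\tau=\sum_{\sigma\subset\tau}u_\sigma,\qquad S_\tau=\sum_{\sigma\subset\tau}|u_\sigma|^2,\qquad S=\sum_\sigma|u_\sigma|^2 .$$

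\begin{lemma}\label{l:bessel}
We have $S\lesssim\cA_Ku$ pointwise.
\end{lemma}

\begin{proof}
The number $u_\sigma(y)$ is the integral of $u(y-\cdot)\,\omega_K^{1/2}$ against $\check\zeta_\sigma\,\omega_K^{-1/2}$. The latter functions have $L^2$ norm $O(1)$. Their Fourier supports have bounded overlap, because $\omega_K^{-1/2}$ is a polynomial. The claim is now Bessel's inequality.
\end{proof}

If $\tau$ has level $j<J$, a \emph{pair attached to} $\tau$ consists of two children $\tau_1,\tau_2$ of $\tau$ with at least two other children between them. If $\tau$ has level $J$, the only pair attached to it is $\tau_1=\tau_2=\tau$. The next lemma is the broad--narrow decomposition of Bourgain and Guth \cite{BG}.

\begin{lemma}\label{l:broad}
We have $|u|^2\lesssim K^\eps\max|u_{\tau_1}u_{\tau_2}|$ pointwise, the maximum being over all pairs.
\end{lemma}

\begin{proof}
Fix a point and start from an arc $\tau$ of level $0$ with $|u|\le10|u_\tau|$. Let $\tau_1$ be a child of $\tau$ for which $|u_{\tau_1}|$ is largest. If some $\tau_2$ forming a pair with $\tau_1$ satisfies $|u_{\tau_2}|\ge|u_{\tau_1}|/Q$, then $|u_\tau|^2\le Q^3|u_{\tau_1}u_{\tau_2}|$ and we stop. Otherwise $|u_\tau|\le6|u_{\tau_1}|$, and we repeat with $\tau_1$ in place of $\tau$. There are at most $J$ steps, and $36^J\le K^\eps$.
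\end{proof}

For a single pair we localize the classical $L^4$ argument of Fefferman and C\'ordoba.

\begin{lemma}\label{l:bilinear}
There is $c_1>0$ such that the following holds. Let $(\tau_1,\tau_2)$ be attached to an arc $\tau$ of level $j$, and suppose that $\nu=Q^{-j}$ is at least $K/R$. Then for all $B>0$,
$$B^2\,\bigl|\{|u_{\tau_1}u_{\tau_2}|>B\}\bigr|\lesssim\int(S_\tau-c_1B/K)_+^2 .$$
\end{lemma}

\begin{proof}
Let $E$ be the rectangle centered at $0$ with sides $K/\nu$ and $K$, the first side pointing towards the midpoint of $\tau$. Choose a Schwartz function $\chi$ with $|\chi|\ge1$ on $E$ and $\|\chi\|_2^2\lesssim|E|$, whose Fourier transform is supported in the dual rectangle. For $z\in\R^2$ put
$$f_i=\chi(\cdot-z)u_{\tau_i},\qquad m(z)=\|\chi\|_2^{-2}\int|\chi(y-z)|^2S_\tau(y)\,dy .$$
The functions $\chi(\cdot-z)u_\sigma$ have boundedly overlapping Fourier supports, so $\|f_i\|_2^2\lesssim|E|\,m(z)$.

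Both $1/R$ and $K^{-2}$ are at most $\nu/K$. Hence the Fourier support $\Omega_i$ of $f_i$ lies within $O(\nu/K)$ of the unit circle and within $O(1/K)$ of $\tau_i$. In particular $|\Omega_i|\lesssim\nu^2/K$. We also have
$$|\Omega_1\cap(\xi-\Omega_2)|\lesssim\nu/K^2=|E|^{-1}\qquad\text{for all }\xi .$$
If $\nu K$ is bounded, this follows from the bound on $|\Omega_1|$. If $\nu K$ is large, it holds because we are intersecting two annuli of thickness $O(\nu/K)$ where they cross at an angle $\asymp\nu$. Cauchy--Schwarz and Plancherel now give
$$\|f_1f_2\|_\infty\lesssim\frac{\nu^2}K|E|\,m(z)\le Km(z),\qquad \|f_1f_2\|_2^2\lesssim|E|\,m(z)^2 .$$

By the first bound, the set $U=\{|u_{\tau_1}u_{\tau_2}|>B\}$ meets $E+z$ only if $m(z)\ge2c_1B/K$, for a suitable $c_1>0$. By the second,
$$B^2\,|U\cap(E+z)|\lesssim|E|\,(m(z)-c_1B/K)_+^2 .$$
We integrate over $z$ and apply Jensen's inequality, $m$ being an average of translates of $S_\tau$.
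\end{proof}

\begin{proof}[Proof of Proposition \ref{p:plane}]
By Lemma \ref{l:broad}, the set $\{|u|>A\}$ is covered by the sets $\{|u_{\tau_1}u_{\tau_2}|>B\}$, where $B=c_2K^{-\eps}A^2$ and $c_2>0$ is a constant. Pairs with $\nu<K/R$ exist only if $K^2>R$. For such a pair, Cauchy--Schwarz on the Fourier side and \eqref{e:alt} give
$$|u_{\tau_1}u_{\tau_2}|\lesssim\frac\nu R\|u\|_2^2\le\frac K{R^2}\|u\|_2^2\le cK^{-\eps}A^2,$$
so the corresponding set is empty if $c$ is small.

To the other pairs we apply Lemma \ref{l:bilinear}. There are $O(1)$ pairs attached to each arc, and on each of the $J+1\lesssim K^\eps$ levels,
$$\sum_\tau(S_\tau-c_1B/K)_+^2\le(S-c_1B/K)_+^2 .$$
Lemma \ref{l:bessel} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:energy}}\label{s:energy}

To use Proposition \ref{p:plane} we must control $|\psi|^2$ at all frequencies up to $s/K$, whereas \eqref{e:hyp} stops at $\sqrt N$. The gap is filled by a duality between the frequencies $L$ and $N/L$.

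\subsection{Matrix coefficients}
Write the unit quaternions $g\in\SU(2)$ as $g=\cos\theta+x\sin\theta$, with $\theta\in[0,\pi]$ and $x\in\Sh^2$. The Haar probability measure is $\frac2\pi\sin^2\theta\,d\theta\,dx$. Let $\pi_s(g)f(x)=f(g^{-1}xg)$ be the action on $\cH_s$, and let $\chi_s$ be its character.

The matrix coefficients of $\pi_s$ are the spherical harmonics of degree $2s$ on $\Sh^3$. Separating variables, we get for $X\in\cE_l$
\begin{equation}\label{e:coef}
\tr(\pi_s(g)X)=N^{-1/2}\,\frac{v_l(\theta)}{\sin\theta}\,Y_X(x),\qquad Y_X\in\cH_l .
\end{equation}
Here $v_l$ is the positive multiple of $(\sin\theta)^{l+1}C^{(l+1)}_{2s-l}(\cos\theta)$ with $\int_0^\pi v_l^2\,d\theta=\pi/2$, and $C^{(l+1)}_{2s-l}$ is the Gegenbauer polynomial. By Schur orthogonality, $X\mapsto Y_X$ is an equivariant isometry from $\cE_l$ onto $\cH_l$.

We recall some classical identities for these functions (see \cite{VMK}, where $v_l/\sin\theta$ is, up to normalization, a generalized character). We also regard them as functions of $t=\cot\theta\in\R$, so that $|dt|=d\theta/\sin^2\theta$. Primes always denote $d/d\theta$. We have $v_0=\sin N\theta$ and
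\begin{equation}\label{e:ode}
v_l''+N^2v_l=\frac{l(l+1)}{\sin^2\theta}\,v_l .
\end{equation}
Put $r_l=\sqrt{N^2-l^2}$ and $v_N=0$. Factoring \eqref{e:ode} gives $v_l'+ltv_l=r_lv_{l-1}$ and $-v_{l-1}'+ltv_{l-1}=r_lv_l$. Hence, for $l\ge1$,
\begin{equation}\label{e:ladder}
\begin{aligned}
(2l+1)\,t\,v_l&=r_lv_{l-1}+r_{l+1}v_{l+1},\\
(2l+1)\,v_l'&=(l+1)r_lv_{l-1}-l\,r_{l+1}v_{l+1}.
\end{aligned}
\end{equation}
Finally,
\begin{equation}\label{e:orth}
\int_\R v_lv_{l'}\,dt=\frac{\pi N}{2l+1}\,\delta_{l,l'} .
\end{equation}
Orthogonality follows from \eqref{e:ode}. The norm is Fej\'er's integral for $l=0$, and the other norms follow by computing $\int tv_lv_{l+1}\,dt$ in two ways (with $v_{-1}=\cos N\theta$ when $l=0$).

\begin{lemma}\label{l:radial}
For $1/N\le\Theta\le1$ and $0\le l\le 2s$,
$$\int_0^\Theta v_l^2\,d\theta\lesssim\Theta\Bigl(1+\frac l{N\Theta}\Bigr)^{-5}.$$
\end{lemma}

\begin{proof}
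Suppose first that $l>N\Theta$, so that $l\ge2$. For $\theta\le\Theta$ we have $t\gtrsim1/\Theta$. Using \eqref{e:ladder} twice and then \eqref{e:orth},
$$\int_0^\Theta v_l^2\,d\theta\lesssim\Theta^6\int_\R t^4v_l^2\,dt\lesssim\Theta^6(N/l)^5 .$$

Now let $l\le N\Theta$. By \eqref{e:orth}, the range $\sin\theta\le2(l+1)/N$ contributes $O((l+1)/N)=O(\Theta)$. By \eqref{e:ode}, the function
$$I(\theta)=(v_l')^2+\Bigl(N^2-\frac{l(l+1)}{\sin^2\theta}\Bigr)v_l^2$$
is nondecreasing on $(0,\pi/2]$, and $\int_0^\pi(v_l')^2\,d\theta\lesssim N^2$. For $\theta\le1$, $I(\theta)$ is at most its average over $[1,\pi/2]$, which is $O(N^2)$. Hence $v_l=O(1)$ on the remaining range.
\end{proof}

\subsection{A duality for the energy}
A class function $W$ on $\SU(2)$ acts on $\cH_l$ and on $\cE_l$ by the scalar $\widehat W(l)=(2l+1)^{-1}\int W\chi_l$. We write $W*f$ for its action on functions on $\Sh^2$. For $L\ge1$ we will use the probability density
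$$W_L=\Bigl(\sum_{j\le L/2}(2j+1)\chi_j\Bigr)^2\Big/\sum_{j\le L/2}(2j+1)^2 ,$$
where $j$ runs over nonnegative integers. We have $W_L\gtrsim L^3$ for $\theta\le1/L$. Consequently, for $f\ge0$,
\begin{equation}\label{e:ball}
L^2\int_{d(x,x')\le1/L}f(x')\,dx'\lesssim W_L*f(x).
\end{equation}
By the Clebsch--Gordan rule, $0\le\widehat W_L\le1$, with $\widehat W_L(l)=0$ for $l>L$ and $\widehat W_L(l)\gtrsim1$ for $l\le L/2$.

Part (iii) of the next lemma is an elementary form of the spectral reciprocity for fourth moments (compare \cite{HK}).

\begin{lemma}\label{l:dual}
Let $0\le X\le X'$ be operators on $\cH_s$, and let $\psi\in\cH_s$. Then
\begin{enumerate}
\item[(i)] $M_X(L)\lesssim M_{X'}(L)$ for $L\ge1$;
\item[(ii)] $M_X(L')\lesssim(L'/L)^3M_X(L)$ for $L'\ge L\ge1$;
\item[(iii)] $M_\psi(L)\lesssim(L^2/N)\,M_\psi(N/L)$ for $1\le L\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Phi_X(g)=N\tr\bigl(X\pi_s(g)X\pi_s(g)^{-1}\bigr)$. Then $0\le\Phi_X\le\Phi_{X'}$, and $\int W\Phi_X=N\sum_l\widehat W(l)\|X_l\|^2$ for every class function $W$. We claim that
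\begin{equation}\label{e:local}
M_X(L)\asymp L^3\int_{\theta\le1/L}\Phi_X(g)\,dg .
\end{equation}
The lower bound for $M_X(L)$ follows by taking $W=W_L$. For the upper bound take $W=b*b$, where $b$ is the normalized indicator function of $\{\theta\le1/(2L)\}$. This $W$ is $O(L^3)$ and is supported in $\{\theta\le1/L\}$, while $\widehat W=\hat b^2$ is nonnegative and is $\gtrsim1$ for $l\le L$. Parts (i) and (ii) follow from \eqref{e:local}.

If $X=\langle\,\cdot\,,\psi\rangle\psi$, then $\Phi_X(g)=N|\tr(\pi_s(g)X)|^2$. By \eqref{e:local}, \eqref{e:coef} and Lemma \ref{l:radial},
$$M_\psi(L)\lesssim L^3\sum_l\|X_l\|^2\int_0^{1/L}v_l^2\,d\theta\lesssim\frac{L^2}N\sum_{j\ge0}2^{-5j}M_\psi(2^jN/L).$$
Now (iii) follows from (ii).
\end{proof}

\begin{lemma}\label{l:freq}
Let $\psi$ be as in Theorem \ref{t:energy}, and let $(|\psi|^2)_l$ be the component of $|\psi|^2$ in $\cH_l$. For $1\le K\le\sqrt N$,
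$$\sum_{l\le K}\|(|\psi|^2)_l\|_\infty\lessapprox K^{1-\eta/2},\qquad\sum_{K<l\le s/K}\|(|\psi|^2)_l\|_2^2\lessapprox K^{-\eta}.$$
\end{lemma}

\begin{proof}
Consider the equivariant map sending $X\in\End(\cH_s)$ to the restriction of its kernel to the diagonal. Composed with its adjoint, it has kernel $N^2P_s(x\cdot x')^2$, where $P_s$ is the Legendre polynomial. So for $X=\langle\,\cdot\,,\psi\rangle\psi$ and $l\le s$,
$$\|(|\psi|^2)_l\|_2^2=\|X_l\|^2\,\frac{N^2}2\int_{-1}^1P_s^2P_l\lesssim\frac{N\|X_l\|^2}{l+1},$$
by Adams' formula for the integral of three Legendre polynomials. Since $\|f\|_\infty\le\sqrt{2l+1}\,\|f\|_2$ on $\cH_l$, the first sum is $\lesssim(KM_\psi(K))^{1/2}\lessapprox K^{1-\eta/2}$.

For the second sum, \eqref{e:hyp} and Lemma \ref{l:dual}(iii) give
$$M_\psi(L)/L\lessapprox L^{-\eta}+(L/N)^\eta\qquad(1\le L\le N),$$
and we add this over dyadic $L$ between $K$ and $2s/K$.
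\end{proof}

\subsection{From the plane to the sphere}
On balls of radius $s^{-1/3}$, a spherical harmonic behaves like a monochromatic wave in the plane. Let $\lambda^2=s(s+1)$ and $R_0=s^{2/3}$. Around any point of $\Sh^2$ take stereographic coordinates $y\in\R^2$, scaled so that the metric is $\lambda^{-2}(1+|y|^2/4\lambda^2)^{-2}|dy|^2$. Fix a smooth $\chi$, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$, and put $u_0(y)=\chi(y/R_0)\psi(y)$.

\begin{lemma}\label{l:flat}
Let $\|\psi\|_2\le1$, $\delta>0$ and $R=R_0s^{-\delta/10}$. Let $\hat u$ be the restriction of $\hat u_0$ to $\{||\xi|-1|\le1/R\}$. Then $\|u-u_0\|_\infty\lesssim_\delta s^{-10}$.
\end{lemma}

\begin{proof}
Let $\Delta_0=\partial_1^2+\partial_2^2$. The eigenvalue equation reads $(\Delta_0+1)\psi=U\psi$, where $U=1-(1+|y|^2/4\lambda^2)^{-2}$. For $|y|\le2R_0$ we have
$$|\partial^\beta U|\lesssim s^{-2}R_0^{2-|\beta|}=R_0^{-1-|\beta|},\qquad|\partial^\beta\psi|\lesssim s^{1/2}.$$
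We use the identity
$$(\Delta_0+1)(a\,\partial^\alpha\psi)=(\Delta_0a)\,\partial^\alpha\psi+2\nabla a\cdot\nabla\partial^\alpha\psi+a\,\partial^\alpha(U\psi).$$
It shows by induction that $(\Delta_0+1)^ju_0=\sum_{|\alpha|\le j}a_\alpha\partial^\alpha\psi$, with $a_\alpha$ supported in $|y|\le2R_0$ and $|\partial^\beta a_\alpha|\lesssim R_0^{-j-|\beta|}$. Therefore
$$|\hat u_0(\xi)|\lesssim_j s^2\bigl(R_0\,||\xi|^2-1|\bigr)^{-j}.$$
Outside the annulus the quantity in parentheses is at least $s^{\delta/10}$. We take $j$ large and integrate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:energy}]
Fix a small $\delta>0$. Since $\|\psi\|_\infty\le\sqrt N$, it is enough to show that
\begin{equation}\label{e:weak}
\bigl|\{|\psi|>A\}\bigr|\lesssim_\delta s^{O(\delta)}A^{-16/(4-\eta)}\qquad\text{for }1\le A\le\sqrt N .
\end{equation}
Put $K=s^{-\delta}A^{4/(4-\eta)}$. If $K\le s^\delta$ then \eqref{e:weak} is trivial. So we may assume
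$$s^\delta\le K\le N^{4/7},\qquad A^2\ge s^{3\delta/2}K^{2-\eta/2}.$$

We apply Proposition \ref{p:plane}, with $\eps=\delta/10$ and with $A/2$ in place of $A$, to the function $u$ of Lemma \ref{l:flat}. Let us check \eqref{e:alt}. By \eqref{e:ball} with $L=s^{1/3}/2$ and Lemma \ref{l:freq},
\begin{equation}\label{e:mass}
\|u\|_2^2\le\|u_0\|_2^2\lessapprox R_0^2\,s^{(1-\eta/2)/3}.
\end{equation}
If $K^2>R$, then $s^{1/3}<Ks^{\delta/20}$, and so
$$KR^{-2}\|u\|_2^2\lessapprox s^{\delta/4}K^{2-\eta/2}\le s^{-\delta}A^2 .$$
Thus \eqref{e:alt} holds for large $s$. The threshold in the proposition is at least $B=s^\delta K^{1-\eta/2}$, and we obtain
\begin{equation}\label{e:patch}
A^4\,\bigl|\{|y|\le R_0:|\psi(y)|>A\}\bigr|\lesssim s^\delta\int_{\{\cA_Ku\ge B\}}(\cA_Ku)^2\,dy .
\end{equation}

By Lemma \ref{l:flat}, $\cA_Ku\lesssim\cA_Ku_0$ on the domain of integration. This domain lies in $\{|y|\le3R_0\}$, since outside that ball \eqref{e:mass} gives $\cA_Ku_0\lessapprox s^{1/3}(K/R_0)^{10}\lesssim s^{-1/2}$. Inside the ball, a dyadic decomposition of $\omega_K$ and \eqref{e:ball} give $\cA_Ku_0\lesssim D$, where
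$$D=\sum_{j\ge0,\ 2^j\le s/K}2^{-j}\,W_{s/(2^jK)}*|\psi|^2 .$$
The function $D$ on $\Sh^2$ does not depend on the chart. We cover the sphere by charts $\{|y|\le R_0\}$ whose triples have bounded overlap, and add up \eqref{e:patch}. For some constant $c'>0$ this gives
$$A^4\,\bigl|\{|\psi|>A\}\bigr|\lesssim s^\delta\int_{\{D\ge c'B\}}D^2 .$$

Now $D=\sum_{l\le s/K}d_l\,(|\psi|^2)_l$ with $|d_l|\le2$. Split it as $D=D^{\rm lo}+D^{\rm hi}$, where $D^{\rm lo}$ consists of the terms with $l\le\min(K,\sqrt N)$. By Lemma \ref{l:freq}, $\|D^{\rm lo}\|_\infty\le c'B/2$ for large $s$, so $D\le2|D^{\rm hi}|$ wherever $D\ge c'B$. If $K>\sqrt N$ then $D^{\rm hi}=0$. Otherwise $\|D^{\rm hi}\|_2^2\lessapprox K^{-\eta}$, by the same lemma. Hence
$$A^4\,\bigl|\{|\psi|>A\}\bigr|\lessapprox s^\delta K^{-\eta}\le s^{2\delta}A^{-4\eta/(4-\eta)},$$
which is \eqref{e:weak}.
\end{proof}

\section{Hecke Eigenfunctions on the Sphere}\label{s:hecke}

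Let $\psi\in\cH_s$ be a normalized Hecke eigenfunction, with $T_n\psi=\lambda(n)\psi$. Let $P$ be the orthogonal projection of $\cH_s$ onto the joint eigenspace containing $\psi$. By Lemma \ref{l:dual}(i),
\begin{equation}\label{e:psiP}
M_\psi(L)\lesssim M_P(L),
\end{equation}
so it suffices to bound the energy of $P$. The rotation group of the cube, isomorphic to $S_4$, normalizes $1+2\cO$, and so it commutes with $P$. Since $P$ is real and symmetric, $\tr(\pi_s(g)P)=\tr(\pi_s(g^{-1})P)$. Hence $P_l=0$ for odd $l$, by \eqref{e:coef}.

\subsection{Modular forms}
We collect the results from the theory of automorphic forms that we need. Put
$$k=2s+2,\qquad\kappa=l+\tfrac32,\qquad c_r=\frac{\Gamma(r-1)}{(4\pi)^{r-1}},\qquad e(z)=e^{2\pi iz}.$$
Write quaternions as $\gamma=a+\alpha$, with $a$ real and $\alpha\in\R^3$ pure. Then $1+2\cO$ is the disjoint union of $I_0\times\Lambda_0$ and $I_1\times\Lambda_1$, where
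$$I_0=1+2\Z,\quad\Lambda_0=(2\Z)^3,\qquad I_1=2\Z,\quad\Lambda_1=(1+2\Z)^3 .$$
For $j=0,1$ and $Y\in\cH_l$, with $l\ge2$ even, define
\begin{gather*}
\vartheta_j(z)=\sum_{a\in I_j}e(a^2z),\qquad h_{j,Y}(z)=\sum_{0\ne\alpha\in\Lambda_j}|\alpha|^l\,Y\Bigl(\frac\alpha{|\alpha|}\Bigr)e(|\alpha|^2z),\\
f(z)=\sum_{n\text{ odd}}\lambda(n)n^{\frac{k-1}2}e(nz).
\end{gather*}
These are modular forms of weights $\frac12$, $\kappa$ and $k$, and the last two are cuspidal \cite{Shi}; $f$ is a theta series by \eqref{e:Theta} below. They are all invariant under one normal subgroup $\widetilde\Gamma$ of finite index in $\Mp_2(\Z)$, independent of $s$, $l$ and $Y$. We may assume that the stabilizer of $\infty$ in $\widetilde\Gamma$ is generated by a translation $z\mapsto z+w$. All Petersson products are taken for $\widetilde\Gamma$. By Poisson summation, for $\gamma\in\Mp_2(\Z)$,
\begin{equation}\label{e:thetacusp}
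\vartheta_j|\gamma=\sum_{a\in\frac14\Z}b_{j,\gamma}(a)\,e(a^2z),\qquad b_{j,\gamma}(a)=O(1).
\end{equation}

\smallskip\noindent\textbf{(A) The form $f$.}
The $T_n$ are the usual Hecke operators for the projective unit group of the rational Hamilton quaternions, at level $1+2\cO_2$. This level subgroup is normal in the local group at $2$, with quotient $S_4$. By the Jacquet--Langlands correspondence \cite{JL} and strong multiplicity one, each joint eigenspace in $\cH_s$ is an irreducible representation of $S_4$. In particular $\tr P\le3$. The $\lambda(n)$ are the normalized eigenvalues of a newform of weight $k$ and level dividing $8$, and distinct eigenspaces give orthogonal forms $f$. By Rankin--Selberg theory and \cite{HL},
\begin{equation}\label{e:HL}
k\,c_k\lessapprox\|f\|^2 .
\end{equation}
Deligne's bound \cite{Del} holds at every cusp: for $\gamma\in\Mp_2(\Z)$,
\begin{equation}\label{e:Deligne}
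f|\gamma=\sum_{0<n\in w^{-1}\Z}\lambda_\gamma(n)\,n^{\frac{k-1}2}e(nz),\qquad|\lambda_\gamma(n)|\lesssim_\eps n^\eps .
\end{equation}
Indeed, $\lambda_\gamma(n)$ is the eigenvalue at the odd part of $n$ times a value of a normalized $2$-adic Whittaker function. Only finitely many such functions occur as $s$ varies, and they are bounded, because the local representation at $2$ is one of five discrete series.

\smallskip\noindent\textbf{(B) The forms $h_{j,Y}$.}
For even $l\ge2$, let $\cB_l$ be an orthonormal basis of Hecke eigenfunctions of the $S_4$-invariant subspace of $\cH_l$. Put $\cB(L)=\bigcup_{l\le L}\cB_l$. The elements $\phi\in\cB_l$ correspond to distinct newforms of weight $2l+2$ and level $2$, whose central $L$-values we denote by $L(\frac12,\phi)$. For fixed $j$ and $l$, the forms $h_{j,\phi}$ are orthogonal, and
\begin{equation}\label{e:Rallis}
\|h_{j,\phi}\|^2\lesssim\kappa\,c_\kappa\,|L(\tfrac12,\phi)| .
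\end{equation}
This is the Rallis inner product formula (see \cite{GQT}, and \cite{Nel1} for this dual pair). Up to a constant, the formula expresses $\|h_{j,\phi}\|^2$ as the central value, with its Euler factor at $2$ removed, times local factors at $2$ and $\infty$. At both places the orthogonal group is compact, and by Schur orthogonality the factor is the squared $L^2$ norm of the local Schwartz function. This is $O(1)$ at $2$, and at $\infty$ it is
$$\int_{\R^3}|\alpha|^{2l}\,|\phi(\alpha/|\alpha|)|^2e^{-4\pi|\alpha|^2}d\alpha\asymp\kappa\,c_\kappa .$$

\smallskip\noindent\textbf{(C) Central values.}
We use the standard fourth moment bound
\begin{equation}\label{e:fourth}
\sum_{\phi\in\cB(L)}|L(\tfrac12,\phi)|^4\lesssim_\eps L^{2+\eps}.
\end{equation}
It follows from the approximate functional equation and the large sieve inequality for holomorphic forms of fixed level and weight at most $2L+2$ \cite[Theorem 2]{DI}.

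\subsection{A large sieve inequality}
The orthogonality relation \eqref{e:orth} survives when the integral is replaced by a sum, even though $v_l$ may oscillate many times between consecutive points.

\begin{lemma}\label{l:sieve}
Let $2\le L\le\sqrt N$. Let $(t_a)$ be real numbers at mutual distance at least $\Delta$, where $\Delta\lesssim1$. Then for all complex $\beta_a$,
$$\sum_{L\le l<2L}\Bigl|\sum_a\beta_a\,v_l(t_a)\Bigr|^2\lesssim\frac N{\Delta L}\sum_a\frac{|\beta_a|^2}{1+(Lt_a/N)^2}.$$
\end{lemma}

\begin{proof}
Norms in this proof are those of $L^2(\R,dt)$. Let $F=\sum_{1\le l\le2L}z_lv_l$ with real $z_l$, and put
$$\widetilde F=\sum_l l(l+1)z_lv_l,\qquad E=F^2+N^{-2}(F')^2 .$$
By \eqref{e:ladder} and \eqref{e:orth}, $\|F'\|\lesssim N\|F\|$ and $\|\widetilde F\|\lesssim L^2\|F\|\le N\|F\|$. By \eqref{e:ode},
$$\frac{dE}{dt}=-2N^{-2}F'\widetilde F .$$
So both $E$ and $dE/dt$ have $L^1$ norm $O(\|F\|^2)$. Comparing $E(t_a)$ with the average of $E$ over an interval of length $\Delta$, as in Gallagher's proof of the classical large sieve, we get
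\begin{equation}\label{e:gallagher}
\sum_aF(t_a)^2\le\sum_aE(t_a)\le\frac1\Delta\int E\,dt+\int\Bigl|\frac{dE}{dt}\Bigr|\,dt\lesssim\frac{\|F\|^2}\Delta .
\end{equation}

Now suppose that only $L\le l<2L$ occur in $F$. By \eqref{e:ladder}, the function $(L/N)\,tF$ is a combination of the $v_l$ with $1\le l<2L+1$, of norm $O(\|F\|)$, and \eqref{e:gallagher} applies to it in the same way. Hence
$$\sum_a\bigl(1+(Lt_a/N)^2\bigr)|F(t_a)|^2\lesssim\frac N{\Delta L}\sum_l|z_l|^2 .$$
This extends to complex $z_l$, and the lemma is the dual inequality.
\end{proof}

\subsection{The mass distribution on the space of great circles}
For $x\in\Sh^2$, let $e_x\in\cH_s$ be a unit highest weight vector for the axis $x$, that is, a Gaussian beam on the great circle $x^\perp$. Put
$$\mu(x)=N\langle Pe_x,e_x\rangle\ge0,\qquad\text{so that}\quad\int_{\Sh^2}\mu=\tr P\le3 .$$
By equivariance, the component of $\mu$ in $\cH_l$ is $\mu_l=\varrho_l\sqrt N\,Y_{P_l}$ for a scalar $\varrho_l$. Since $|\langle e_x,e_{x'}\rangle|^2=(\frac{1+x\cdot x'}2)^{2s}$, Rodrigues' formula gives $|\varrho_l|^2=\prod_{i=1}^l\frac{N-i}{N+i}$. Thus $|\varrho_l|\le1$ for all $l$, and
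\begin{equation}\label{e:husimi}
M_P(L)\asymp\sum_{l\le L}\|\mu_l\|_2^2=(\tr P)^2+\sum_{\phi\in\cB(L)}|\langle\mu,\phi\rangle|^2\qquad(L\le\sqrt N).
\end{equation}
The following is our main arithmetic estimate.

\begin{prop}\label{p:theta}
For $2\le L\le\sqrt N$ and $V>0$,
$$\sum_{\phi\in\cB(L),\ |L(\frac12,\phi)|\le V}|\langle\mu,\phi\rangle|^2\lessapprox VL^{1/2}.$$
\end{prop}

\begin{proof}
By dyadic summation it is enough to treat the even $l$ with $L\le l<2L$. The contribution of each such $l$ is at most $N|\tr(PX)|^2$ for some $X\in\cE_l$ with $\|X\|\le1$, such that $Y=Y_X$ is a combination of those $\phi\in\cB_l$ with $|L(\frac12,\phi)|\le V$. By (B),
\begin{equation}\label{e:hnorm}
\|h_{j,Y}\|^2\lesssim VL\,c_\kappa .
\end{equation}

We first express $\tr(PX)$ as a Petersson product. Consider the cusp form
\begin{equation}\label{e:Theta}
\Theta_X(z)=\sum_{\gamma\in1+2\cO}|\gamma|^{2s}\tr(\pi_s(\gamma)X)\,e(|\gamma|^2z)=2\sum_{n\text{ odd}}\tr(T_nX)\,n^{\frac{k-1}2}e(nz).
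\end{equation}
Decomposing $T_n$ over the joint eigenspaces and using the orthogonality in (A), we find
\begin{equation}\label{e:extract}
\langle\Theta_X,f\rangle=2\tr(PX)\,\|f\|^2 .
\end{equation}

For $\vartheta=\sum_a b(a)e(a^2z)$ and $h=\sum_{d>0}c(d)e(dz)$, define
$$\{\vartheta,h\}=\sum_{a,d}b(a)c(d)\,n^sd^{-l/2}\,\frac{v_l(\theta)}{\sin\theta}\,e(nz),\qquad n=a^2+d,\quad\cot\theta=\frac a{\sqrt d}.$$
By \eqref{e:coef},
\begin{equation}\label{e:seesaw}
\Theta_X=N^{-1/2}\sum_{j=0,1}\{\vartheta_j,h_{j,Y}\}.
\end{equation}
Put $m=s-l/2$. The weight $n^sd^{-l/2}v_l(\theta)/\sin\theta$ is a constant multiple of $n^mC^{(l+1)}_{2m}(a/\sqrt n)$, hence of the Jacobi polynomial
$$n^mP_m^{(-1/2,\,\kappa-1)}\Bigl(\frac{d-a^2}{d+a^2}\Bigr)=\sum_{i=0}^m(-1)^i\binom{m-\frac12}{m-i}\binom{m+\kappa-1}{i}a^{2i}d^{m-i}.$$
So $\{\cdot,\cdot\}$ is a multiple of the $m$-th Rankin--Cohen bracket for the weights $\frac12$ and $\kappa$. In particular $\{\vartheta,h\}|\gamma=\{\vartheta|\gamma,h|\gamma\}$ for all $\gamma\in\Mp_2(\Z)$ \cite{Coh}.

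Let $G_{j,l}$ be the cusp form of weight $\kappa$ for $\widetilde\Gamma$ such that $\langle h,G_{j,l}\rangle=\langle\{\vartheta_j,h\},f\rangle$ for all cusp forms $h$ of that weight. By \eqref{e:extract}, \eqref{e:seesaw}, \eqref{e:hnorm} and \eqref{e:HL},
\begin{equation}\label{e:reduce}
N|\tr(PX)|^2\lessapprox\frac{VL}{N^2}\cdot\frac{c_\kappa}{c_k^2}\sum_{j=0,1}\|G_{j,l}\|^2 .
\end{equation}

Next we compute the Fourier coefficients of $G_{j,l}$ at every cusp, by Kohnen's method \cite{Koh}. For $\gamma\in\Mp_2(\Z)$ write $G_{j,l}|\gamma=\sum_{0<d\in w^{-1}\Z}A_\gamma(d)e(dz)$. By equivariance,
$$\langle h,G_{j,l}|\gamma\rangle=\langle\{\vartheta_j|\gamma,h\},f|\gamma\rangle .$$
Take for $h$ the Poincar\'e series formed from $e(dz)$, which converges since $\kappa>2$, and unfold both sides. On the right the unfolded integral converges absolutely, because its integrand is $O((\operatorname{Im}z)^{(l-3)/2})$ near the real axis and $l\ge2$. Using $\sqrt n\sin\theta=\sqrt d$, we obtain
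\begin{equation}\label{e:adjoint}
c_\kappa\,d^{1-\kappa}\,\overline{A_\gamma(d)}=c_k\,d^{-\frac{l+1}2}\,\Sigma_{j,\gamma,l}(d),
\end{equation}
where, with $v_l$ regarded as a function of $t$,
$$\Sigma_{j,\gamma,l}(d)=\sum_{a\in\frac14\Z}b_{j,\gamma}(a)\,\overline{\lambda_\gamma(a^2+d)}\;v_l\Bigl(\frac a{\sqrt d}\Bigr).$$
Only terms with $a^2\in w^{-1}\Z$ occur here.

A fundamental domain for $\widetilde\Gamma$ is covered by finitely many translates of the strip $0\le\operatorname{Re}z\le w$, $\operatorname{Im}z\ge\sqrt3/2$. Since $\kappa\le3L$, the tail bound for the gamma distribution gives
$$\int_{\sqrt3/2}^\infty e^{-4\pi dy}y^{\kappa-2}\,dy\lesssim c_\kappa\,d^{1-\kappa}e^{-d/L}.$$
By Parseval's identity and \eqref{e:adjoint},
\begin{equation}\label{e:Gnorm}
\frac{c_\kappa}{c_k^2}\,\|G_{j,l}\|^2\lesssim\sum_{\gamma\in\widetilde\Gamma\backslash\Mp_2(\Z)}\ \sum_{0<d\in w^{-1}\Z}d^{-1/2}e^{-d/L}\,|\Sigma_{j,\gamma,l}(d)|^2 .
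\end{equation}

The point is that $\Sigma_{j,\gamma,l}(d)$ depends on $l$ only through $v_l$. We can therefore apply Lemma \ref{l:sieve}, with $t_a=a/\sqrt d$ and $\Delta=1/(4\sqrt d)$. By \eqref{e:thetacusp} and \eqref{e:Deligne},
$$\sum_{L\le l<2L}|\Sigma_{j,\gamma,l}(d)|^2\lesssim_\eps\frac{N\sqrt d}L\sum_{a\in\frac14\Z}\frac{(a^2+d)^\eps}{1+\bigl(La/(N\sqrt d)\bigr)^2}\lesssim_\eps(Nd)^{2\eps}\,\frac{N^2d}{L^2}.$$
Inserting this in \eqref{e:Gnorm} and \eqref{e:reduce}, we find that the total contribution of $L\le l<2L$ is
$$\lessapprox\frac VL\sum_{0<d\in w^{-1}\Z}(Nd)^{2\eps}\,d^{1/2}e^{-d/L}\lesssim N^{3\eps}\,VL^{1/2}.$$
Since $\eps$ is arbitrary, the proposition follows.
\end{proof}

\subsection{The improvement beyond the fourth moment}

\begin{proof}[Proof of Theorem \ref{t:main}]
We apply Theorem \ref{t:energy} twice. Let $2\le L\le\sqrt N$. By \eqref{e:fourth}, every $\phi\in\cB(L)$ satisfies $|L(\frac12,\phi)|\lessapprox L^{1/2}$. Proposition \ref{p:theta}, with \eqref{e:husimi} and \eqref{e:psiP}, then gives $M_\psi(L)\lessapprox L$. By Theorem \ref{t:energy} with $\eta=0$, we have $\|\psi\|_4\lessapprox1$. This holds for Hecke eigenfunctions of every degree. In particular
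\begin{equation}\label{e:L4}
\|\phi\|_4\lesssim_\eps L^\eps\qquad\text{for all }\phi\in\cB(L).
\end{equation}

Now put $\tilde\mu=W_L*\mu$ and $E=\|\tilde\mu\|_2^2$. By \eqref{e:psiP}, Lemma \ref{l:dual}(ii), \eqref{e:husimi} and the properties of $\widehat W_L$,
$$M_\psi(L)\lesssim M_P(L/2)\lesssim E=(\tr P)^2+\sum_{\phi\in\cB(L)}|\langle\tilde\mu,\phi\rangle|^2 .$$
Let $V\ge1$. Since $|\langle\tilde\mu,\phi\rangle|\le|\langle\mu,\phi\rangle|$, Proposition \ref{p:theta} shows that the $\phi$ with $|L(\frac12,\phi)|\le V$ contribute $\lessapprox VL^{1/2}$. By \eqref{e:fourth}, the number of remaining $\phi$ is $\lessapprox L^2V^{-4}$. For these we use the positivity of $\mu$, which gives $\|\tilde\mu\|_1\le3$. By H\"older's inequality and \eqref{e:L4},
$$|\langle\tilde\mu,\phi\rangle|^2\le\|\tilde\mu\|_{4/3}^2\|\phi\|_4^2\le\|\tilde\mu\|_1\|\tilde\mu\|_2\|\phi\|_4^2\lessapprox E^{1/2}.$$
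Altogether $E\lessapprox VL^{1/2}+L^2V^{-4}E^{1/2}$, and therefore
$$E\lessapprox VL^{1/2}+L^4V^{-8}.$$
The choice $V=L^{7/18}$ gives $M_\psi(L)\lessapprox L^{8/9}$. Theorem \ref{t:energy} with $\eta=1/9$ yields $\|\psi\|_p\lessapprox1$ for $p=144/35$, and hence for all smaller $p$.
\end{proof}

\begin{remark}
A bound $L(\frac12,\phi)\lesssim_\eps l^{\beta+\eps}$ for $\phi\in\cB_l$, with $0\le\beta\le\frac12$, can be inserted directly in Proposition \ref{p:theta}. It gives $\eta=\frac12-\beta$ and the range $p\le32/(7+2\beta)$. The Weyl exponent $\beta=\frac13$, which is known in level one but for which we know no reference in level two, would give $p\le96/23$. The Lindel\"of hypothesis for these $\mathrm{GL}_2$ $L$-functions alone would give $p\le32/7$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ber} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977).

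\bibitem{BSS} S. B\"ocherer, P. Sarnak and R. Schulze-Pillot, \emph{Arithmetic and equidistribution of measures on the sphere}, Comm. Math. Phys. 242 (2003).

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

\bibitem{BLM} S. Brooks and E. Le Masson, \emph{$L^p$ norms of eigenfunctions on regular graphs and on the sphere}, arXiv:1710.10922.

\bibitem{Coh} H. Cohen, \emph{Sums involving the values at negative integers of $L$-functions of quadratic characters}, Math. Ann. 217 (1975).

\bibitem{Del} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES 43 (1974).

\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).

\bibitem{Fis} M. Fischer, \emph{$L^4$-norms of automorphic forms in the depth aspect}, arXiv:2602.19646.

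\bibitem{GQT} W. T. Gan, Y. Qiu and S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).

\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024).

\bibitem{HT} A. Hassell and M. Tacy, \emph{Improvement of eigenfunction estimates on manifolds of nonpositive curvature}, Forum Math. 27 (2015).

\bibitem{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. 140 (1994).

\bibitem{HH} J. Hou and X. Huang, \emph{$L^q$-norm bounds for arithmetic eigenfunctions via microlocal Kakeya--Nikodym estimate}, arXiv:2602.05697.

\bibitem{HK} P. Humphries and R. Khan, \emph{$L^p$-norm bounds for automorphic forms via spectral reciprocity}, Proc. London Math. Soc. (2025).

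\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv:2302.02625.

\bibitem{Koh} W. Kohnen, \emph{Cusp forms and special values of certain Dirichlet series}, Math. Z. 207 (1991).

\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Hecke operators and distributing points on the sphere I, II}, Comm. Pure Appl. Math. 39 (1986) and 40 (1987).

\bibitem{MG} D. Maldague and L. Guth, \emph{Amplitude dependent wave envelope estimates for the cone in $\R^3$}, arXiv:2206.01093.

\bibitem{Mar} S. Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. 165 (2016).

\bibitem{Nel1} P. D. Nelson, \emph{Quantum variance on quaternion algebras, I}, arXiv:1601.02526.

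\bibitem{Nel2} P. D. Nelson, \emph{Quadratic Hecke sums and mass equidistribution}, Int. Math. Res. Not. (2022).

\bibitem{SG} M. Sanchez Garza, \emph{The geodesic restriction problem for arithmetic spherical harmonics}, arXiv:2509.24874.

\bibitem{Shi} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. 97 (1973).

\bibitem{Sog} C. D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. 77 (1988).

\bibitem{Van} J. M. VanderKam, \emph{$L^\infty$ norms and quantum ergodicity on the sphere}, Int. Math. Res. Not. (1997).

\bibitem{VMK} D. A. Varshalovich, A. N. Moskalev and V. K. Khersonskii, \emph{Quantum theory of angular momentum}, World Scientific, 1988.

\end{thebibliography}

\end{document}
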